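\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,a4wide,enumitem}
\setenumerate{label=(\arabic*),topsep=3pt,itemsep=0pt}

\newcommand{\nP}{\textsf{\#P}}
\newcommand{\FP}{\textsf{FP}}
\newcommand{\nCSP}{\textsf{\#CSP}}
\newcommand{\nETH}{\textsf{\#ETH}}
\newcommand{\Eval}{\textsc{Eval}}
\newcommand{\Bool}{\textsc{Bool}}
\newcommand{\redT}{\leq_{\mathrm T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{The Complexity of Weighted \#CSP of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

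\begin{document}
\maketitle

\begin{abstract}
We classify the complexity of weighted counting constraint satisfaction
problems in which each variable occurs at most $\Delta$ times. For every
finite domain, every finite set of non-negative functions and every
$\Delta\geq3$, computing the partition function is either in \FP\ or
\nP-hard. The criterion is decidable, and the hard cases need exponential
time under \nETH. The criterion depends on~$\Delta$, but on a domain of
size~$q$ it agrees with the unrestricted one once $\Delta\geq(q-1)(q+4)/2$.
The main step is a proof of the conjecture of Dyer and Greenhill that the
dichotomy for counting graph homomorphisms holds on graphs of maximum degree
three. We prove this for all non-negative weights. For complex weights, we
show that every hard case of the Cai--Chen dichotomy remains hard, and needs
exponential time under \nETH, at some bounded degree.
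\end{abstract}

\section{Introduction}

This paper determines how the complexity of a weighted counting constraint
satisfaction problem depends on the number of times a variable may be used.
Dyer, Goldberg and Jerrum~\cite{DGJ} proved a dichotomy for non-negative
weights on the Boolean domain, and their theorem has since been extended to
all finite domains~\cite{CCL,CC}. For non-negative weights, each hard problem
is known to stay hard under \emph{some} bound on the number of occurrences,
which depends on the problem~\cite{CS}. That does not say what happens for a
given bound. Beyond the Boolean domain this has been open even for a single
symmetric binary relation.

We write $\nCSP_\Delta(\cF)$ for the problem with constraint functions
from~$\cF$ and at most $\Delta$ occurrences of each variable. We show in
Theorem~\ref{thm:main} that, for non-negative $\cF$ on any finite domain and
any $\Delta\geq3$, this problem is in \FP\ if $\cF$ is ``$\Delta$-balanced'',
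and is \nP-hard otherwise. The property of being $\Delta$-balanced is
decidable. The hardness proof also gives an exponential lower bound under the
counting version of the exponential time hypothesis.

\subsection{Weighted constraint satisfaction}

Fix a domain $[q]=\{0,\ldots,q-1\}$ and a finite set $\cF$ of functions
on~$[q]$, each of positive arity. All values are algebraic numbers and,
except where we say otherwise, they are non-negative reals. An \emph{instance}
$I$ of $\nCSP(\cF)$ has a set of variables and a list of constraints. A
constraint applies a function from~$\cF$ to a tuple of variables, in which
repeats are allowed. The weight of an assignment is the product of the values
of the constraints, and the task is to compute the sum $Z(I)$ of the weights
of all assignments. Our starting point is the following theorem.

\begin{theorem}[Dyer, Goldberg and Jerrum~\cite{DGJ}]\label{thm:DGJ}
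Let $q=2$ and let the weights be non-negative rationals. The problem
$\nCSP(\cF)$ is in \FP\ if each function in $\cF$ is a product of unary
functions, equalities and disequalities, or if each is a multiple of the
indicator of an affine relation over $\mathrm{GF}(2)$. It is \nP-hard in all
other cases.
\end{theorem}

For larger domains, the unweighted case was settled by Bulatov~\cite{Bul} and
by Dyer and Richerby~\cite{DR}. The weighted criterion is expressed using
matrices. A non-negative matrix is \emph{block-rank-1} if any two of its rows
are proportional or have disjoint supports. Equivalently, its support is a
union of rectangles, no two sharing a row or a column, and every $2\times2$
minor inside a rectangle is zero.

Choose some distinct variables of an instance as \emph{terminals}, and sum
the weight over the other variables. We say that the resulting function of the
terminals is \emph{generated} by the instance. A \emph{flattening} of a
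function is a matrix obtained by splitting its arguments into two non-empty
sets, which index rows and columns. The set $\cF$ is \emph{balanced} if every
flattening of every generated function is block-rank-1.

\begin{theorem}[Cai, Chen and Lu~\cite{CCL}]\label{thm:CCL}
If $\cF$ is balanced then $\nCSP(\cF)$ is in \FP, and otherwise it is
\nP-hard. It is decidable whether $\cF$ is balanced.
\end{theorem}

Cai and Chen~\cite{CC} obtained a dichotomy for complex weights. Liu and
Meng~\cite{LM} recently simplified its criterion and proved it decidable.

\subsection{Bounded degree}

The \emph{degree} of an instance is the largest number of occurrences of a
variable, counted with multiplicity. On the Boolean domain the effect of a
degree bound is understood. Cai, Lu and Xia~\cite{CLX} showed that every hard
problem, even with complex weights, is hard at degree~3. Y.~Liu~\cite{Liu}
added an exponential lower bound. Degree~2 belongs to the theory of Holant
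problems, whose Boolean case has been completed by Liu, Meng and
Wang~\cite{LMW}.

Less is known for larger domains. Cai and Szabo~\cite{CS} proved that, if
$\cF$ is not balanced, then $\nCSP_\Delta(\cF)$ is \nP-hard for some $\Delta$
depending on~$\cF$. The most studied special case is that of a symmetric
matrix~$A$, with partition function
\[
Z_A(G)=\sum_{\sigma:V(G)\to[q]}\ \prod_{uv\in E(G)}A_{\sigma(u)\sigma(v)}.
\]
For non-negative $A$, Bulatov and Grohe~\cite{BG} showed that $Z_A$ is in
\FP\ if $A$ is block-rank-1 and is \nP-hard otherwise. Dyer and
Greenhill~\cite{DG} had proved this for $0$-$1$ matrices, with hardness on
graphs of degree bounded in terms of~$A$. They conjectured that degree~3
always suffices. Govorov, Cai and Dyer~\cite{GCD} extended the bounded-degree
result to non-negative matrices, and Cai and Govorov~\cite{CG} extended it to
complex ones. In both papers the bound depends on~$A$, and~\cite{GCD} records
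as open whether any universal bound exists, even for $0$-$1$ matrices.
Exponential lower bounds for $0$-$1$ matrices were given by Chen, Curticapean
and Dell~\cite{CCD}.

\subsection{Some notation}\label{sec:notation}

The hypothesis \nETH\ asserts that, for some $c>0$, the satisfying assignments
of a 3-CNF formula with $n$ variables cannot be counted in deterministic time
$O(2^{cn})$. One may equivalently take $n$ to be the number of
clauses~\cite{DHMTW}. For our problems, the \emph{size} $n$ of an instance is
its number of variables, vertices or nodes. We call a problem \emph{hard} if
\begin{enumerate}
\item it is \nP-hard under polynomial-time Turing reductions ($\redT$), and
\item assuming \nETH, there is a $c>0$ for which it has no $O(2^{cn})$-time
algorithm.
\end{enumerate}
We write $\mathrm P\preceq\mathrm Q$ if $\mathrm P\redT\mathrm Q$ and, for
each $\varepsilon>0$, there is also a Turing reduction with running time
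$O(2^{\varepsilon n})$ and queries of size $O(n)$. The implied constants may
depend on~$\varepsilon$. This relation is transitive, and it passes hardness
from $\mathrm P$ to~$\mathrm Q$.

The block-rank-1 property survives taking submatrices, duplicating rows or
columns, and scaling them by non-negative numbers. If $M$ is not block-rank-1
then neither is $MM^\tp$. Indeed, two rows of $M$ that are neither
proportional nor orthogonal give a positive, non-singular $2\times2$ submatrix
of $MM^\tp$, by the Cauchy--Schwarz inequality.

We say that $\cF$ is \emph{$\Delta$-balanced} if all flattenings are
block-rank-1 for every function generated by an instance of degree at
most~$\Delta$ \emph{in which each terminal occurs exactly once}. A set is
balanced if and only if it is $\Delta$-balanced for all~$\Delta$. To see this,
give each occurrence of a terminal its own variable. A flattening of the old
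function arises from a flattening of the new one by taking a submatrix, and
duplicating rows or columns for any terminals that do not occur.

\subsection{Our results}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $\cF$ be a finite set of non-negative functions on a finite domain, and
let $\Delta\geq3$. If $\cF$ is $\Delta$-balanced then $\nCSP_\Delta(\cF)$ is
in \FP. Otherwise it is hard. Given $\cF$ and $\Delta$, it is decidable
whether $\cF$ is $\Delta$-balanced.
\end{theorem}

\begin{proof}
Tractability and decidability follow from Lemma~\ref{lem:quotient} below and
Theorem~\ref{thm:CCL}.

Suppose that $\cF$ is not $\Delta$-balanced, as witnessed by an instance~$I$
and a flattening~$M$. Then $A=MM^\tp$ is not block-rank-1. Let $G$ be a simple
graph of maximum degree~3. Introduce a tuple of variables for each vertex
of~$G$, of the same length as the tuple of row terminals of~$I$. For each edge
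$uv$, take two copies of~$I$ which share a new tuple of column terminals, and
whose row terminals are the tuples for $u$ and for~$v$. Terminals occur once
in~$I$, so the new instance has degree at most~$\Delta$. It has linear size
and its partition function is $Z_A(G)$. Now apply Theorem~\ref{thm:three}
below.
\end{proof}

\begin{theorem}\label{thm:three}
Let $A$ be a symmetric non-negative matrix that is not block-rank-1. Then
computing $Z_A$ is hard on simple bipartite graphs of maximum degree at
most~$3$.
\end{theorem}

\begin{lemma}\label{lem:quotient}
There is an algorithm which, given $\cF$ and $\Delta\geq3$, either finds that
$\cF$ is not $\Delta$-balanced, or constructs a finite set $\cF_\Delta$ of
non-negative functions on another finite domain such that
\begin{enumerate}
\item $\nCSP_\Delta(\cF)\redT\nCSP(\cF_\Delta)$, and
\item $\cF$ is $\Delta$-balanced if and only if $\cF_\Delta$ is balanced.
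\end{enumerate}
\end{lemma}

Theorem~\ref{thm:three} proves the conjecture of Dyer and Greenhill and
answers the question of~\cite{GCD}. The bound is best possible, since $Z_A$ is
easy to compute on paths and cycles. One might expect degree~3 to suffice for
every unbalanced~$\cF$ as well. It does not, but a bound depending only on the
domain does.

\begin{theorem}\label{thm:threshold}\leavevmode
\begin{enumerate}
\item If $q\geq2$ and $\Delta\geq(q-1)(q+4)/2$, then every $\Delta$-balanced
set on $[q]$ is balanced.
\item For each $\Delta\geq3$ there is a ternary function $f$, on a domain of
size $2\Delta+2$, such that $\{f\}$ is $\Delta$-balanced but not
$(\Delta+1)$-balanced.
\end{enumerate}
\end{theorem}

For $q=2$ the bound in~(1) is~3, so we recover the strengthening of
Theorem~\ref{thm:DGJ} that follows from~\cite{CLX,Liu}. For general $q$ we
recover the theorem of Cai and Szabo, with an explicit degree bound
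independent of~$\cF$ and with an exponential lower bound. Our last result
strengthens the Cai--Chen dichotomy.

\begin{theorem}\label{thm:complex}
Let $\cF$ be a finite set of complex-valued functions on a finite domain.
Either $\nCSP(\cF)$ is in \FP, or $\nCSP_\Delta(\cF)$ is hard for
some~$\Delta$.
\end{theorem}

We do not classify each individual $\Delta$ for complex weights, and we do not
treat $\Delta=2$. Sections~\ref{sec:tools} and~\ref{sec:three} prove
Theorem~\ref{thm:three}, without using any earlier dichotomy.
Sections~\ref{sec:quotient} and~\ref{sec:threshold} prove
Lemma~\ref{lem:quotient} and Theorem~\ref{thm:threshold}.
Theorem~\ref{thm:complex}, which also relies on~\cite{CC,CG,LM}, is proved in
the appendix.

\section{Tools for proving hardness at degree three}\label{sec:tools}

Throughout this section $A$ is non-negative and positive semidefinite. Let
$\Eval_3(A)$ be the problem of computing $Z_A$ on multigraphs of maximum degree
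at most~3. Loops are allowed, and add two to the degree.

\subsection{Networks}

Let $S$ be a Euclidean space. A tensor in $S^{\otimes k}$ has $k$ \emph{legs},
and a tensor with $2k$ legs may be read as an operator on $S^{\otimes k}$. A
\emph{network} is a finite set of nodes labelled by tensors, with some legs
joined in pairs. Contracting the joined legs, using the inner product, gives a
tensor on the remaining legs. If there are none, the network is \emph{closed}
and we obtain a number, its \emph{value}. We call a tensor \emph{algebraic} if
its entries are.

Take $S=\R^{\operatorname{rank}A}$, and choose algebraic vectors $v_x\in S$,
for $x\in[q]$, with $\ip{v_x}{v_y}=A_{xy}$. These span~$S$. Put
\[
T_d=\sum_{x\in[q]}v_x^{\otimes d}\qquad(d=1,2,3).
\]
A \emph{gadget} is a network with labels in $\{T_1,T_2,T_3\}$, and its
\emph{signature} is the tensor it defines. A closed gadget with underlying
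multigraph $G$ has value $Z_A(G)$. So closed gadgets are instances of
$\Eval_3(A)$.

\subsection{Pinning}

We need only to pin to a connected component, as Dyer and Greenhill did
in~\cite[Theorem~4.1]{DG}, but we must do so without raising the degree.

\begin{lemma}\label{lem:pin}
Let $C$ be a connected component of the graph on $[q]$ with edges
$\{xy:A_{xy}>0\}$, and let $A_C$ be the corresponding principal submatrix.
Then $\Eval_3(A_C)\preceq\Eval_3(A)$.
\end{lemma}

\begin{proof}
Let $P\in S^{\otimes2}$ be the orthogonal projector onto the span of
$\{v_x:x\in C\}$. It annihilates all other~$v_x$. Project $P$ orthogonally onto
the span of the signatures of all two-legged gadgets. The result is
$\sum_i\alpha_ig_i$, for finitely many fixed signatures $g_i$ and algebraic
numbers~$\alpha_i$.

We may assume that the input $G$ is connected and has an edge. Cut this edge
to obtain a two-legged gadget with signature~$g$. Inserting $P$ in the cut
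forces the ends of the edge, and hence all vertices, to take values in~$C$.
Therefore $Z_{A_C}(G)=\ip gP=\sum_i\alpha_i\ip g{g_i}$. Each $\ip g{g_i}$ is
the value of a closed gadget.
\end{proof}

\subsection{Interpolation}

We use a form of polynomial interpolation~\cite{Val} that can be iterated and
is closed under limits. Call a set $\cX\subseteq S^{\otimes k}$
\emph{attainable} if there is an algorithm which, given $d\geq1$, runs in time
polynomial in~$d$ and lists $k$-legged gadgets, together with their signatures
$g_1,\ldots,g_s$, such that
\[
x^{\otimes d}\in\operatorname{span}_\R\{g_1^{\otimes d},\ldots,g_s^{\otimes d}\}
\qquad\text{for all }x\in\cX.
\]
The members of $\cX$ need not be algebraic. A tensor $x$ is attainable if
$\{x\}$ is. Note that $x^{\otimes d}$ is determined by the monomials of
degree~$d$ in the entries of~$x$, of which there are polynomially many. So
linear algebra on such powers, over a fixed number field, takes polynomial
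time.

The next lemma uses the block interpolation of Curticapean~\cite{Cur}.

\begin{lemma}\label{lem:interpolate}
Let $\cT$ be a finite set of attainable algebraic tensors. Then the problem of
evaluating closed networks with labels in $\cT$ is $\preceq\Eval_3(A)$.
\end{lemma}

\begin{proof}
Let $p$ be an increasing polynomial that bounds the running times of the
listing algorithms. Divide the $n$ nodes into at most $n/d+|\cT|$ groups, each
consisting of at most $d$ nodes with the same label. For a group of $d'$ nodes
labelled~$x$, solve $x^{\otimes d'}=\sum_ic_ig_i^{\otimes d'}$. This system is
soluble over~$\R$, and hence over the fixed number field containing its
entries. The value of the network is linear in the tensor $x^{\otimes d'}$
placed on the group. So it is a known linear combination of the values of at
most $p(d)^{n/d+|\cT|}$ closed gadgets, each of size at most $p(d)n$. Taking
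$d=n$ gives a polynomial-time reduction. Taking $d$ to be a large constant
gives time $O(2^{\varepsilon n})$ and queries of linear size.
\end{proof}

\begin{lemma}\label{lem:closure}\leavevmode
\begin{enumerate}
\item Every signature is attainable. Attainability of sets is preserved by
taking subsets, finite unions and topological closures, and by including all
real multiples.
\item Fix a network, and let the label of each node range over an attainable
set. The tensors so obtained form an attainable set.
\item Let $\cX$ be an attainable set of operators on $S^{\otimes k}$. Consider
the members of~$\cX$, the inverses of its invertible members, and the real
powers of its positive definite members. The set of all finite products of
these operators is attainable.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate, since the span in the definition is a closed subspace.
For~(2), the $d$th tensor power of the result is a multilinear function of the
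$d$th tensor powers of the labels. So it suffices to substitute the listed
gadgets at the nodes in all possible ways. There are polynomially many ways,
because the network is fixed.

For (3), let $g_1,\ldots,g_s$ be the list for $\cX$ and~$d$. Let $\mathcal A$
be the span of the operators $w^{\otimes d}$, where $w$ is a non-empty product
of the~$g_i$. This is an algebra, of dimension polynomial in~$d$. We find a
basis greedily. We test each $g_i$, and each $wg_i$ for which $w$ has been
kept, and we keep a product if its $d$th tensor power is independent of those
already kept. The kept products have length at most $\dim\mathcal A$. They are
therefore signatures of gadgets of polynomial size, and the computation takes
polynomial time.

The algebra $\mathcal A$ contains $x^{\otimes d}$ for each $x\in\cX$. If $x$ is
invertible, then $(x^{-1})^{\otimes d}$ is a polynomial in $x^{\otimes d}$ with
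no constant term, by the Cayley--Hamilton theorem. If $x$ is positive definite,
the same holds for $(x^t)^{\otimes d}=(x^{\otimes d})^t$, by Lagrange
interpolation on the eigenvalues. Thus $\mathcal A$ contains the $d$th tensor
power of every product in the statement.
\end{proof}

Since $T_2$ is positive definite, all its real powers are attainable,
including the identity~$\Id$. Real powers of gadgets were used in a similar way
in~\cite{GCD,CM}.

\subsection{Limits and commutators}

Generating a Lie algebra by commutators is a standard technique in the study
of quantum gates~\cite{DiV}, and closures of groups generated by gadgets appear
in hardness proofs by Kuperberg~\cite{Kup} and Li~\cite{Li}. We need the
following version. Let $\fg_k$ be the set of operators $X$ on $S^{\otimes k}$
for which $\{e^{sX}:s\in\R\}$ is attainable.

\begin{lemma}\label{lem:lie}\leavevmode
\begin{enumerate}
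\item If $\{g_1,g_2,\ldots\}$ is attainable and
$g_t=\Id+\varepsilon_tX+o(\varepsilon_t)$, where $0<\varepsilon_t\to0$, then
$X\in\fg_k$.
\item The set $\fg_k$ is a real vector space, closed under
$[X,X']=XX'-X'X$.
\item It is closed under conjugation by attainable invertible operators and
under permutation of the tensor factors. If $X\in\fg_k$ then
$X\otimes\Id\in\fg_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we have $e^{sX}=\lim_tg_t^{\lfloor s/\varepsilon_t\rfloor}$ for all
real~$s$, so parts (3) and~(1) of Lemma~\ref{lem:closure} apply. For~(2),
closure under scalars is clear. For sums and brackets, apply (1) and
Lemma~\ref{lem:closure}(2) to
\[
e^{\varepsilon X}e^{\varepsilon X'}=\Id+\varepsilon(X+X')+O(\varepsilon^2),
\qquad
e^{\varepsilon X}e^{\varepsilon X'}e^{-\varepsilon X}e^{-\varepsilon X'}
=\Id+\varepsilon^2[X,X']+O(\varepsilon^3).
\]
Each operation in (3) commutes with exponentiation and is performed by a fixed
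network.
\end{proof}

\subsection{A hard problem}

Let $\Bool$ be the problem of evaluating a connected, bipartite, closed network
over~$\R^2$ whose labels are functions $\{0,1\}^j\to\{0,1\}$ with
$1\leq j\leq3$.

\begin{lemma}\label{lem:bool}
$\Bool$ is hard.
\end{lemma}

\begin{proof}
Given a 3-CNF formula, make a node for each clause, and represent each variable
by a tree of equality functions of arity at most~3. Subdivide every edge with
a binary equality. The network is bipartite, and its size is linear in the
number of clauses. The number of satisfying assignments is the product of the
values of its components, times~2 for each unused variable.
\end{proof}

\section{The proof of Theorem~\ref{thm:three}}\label{sec:three}

Replace each edge of a multigraph $G$ by a path of length four. The result
$G'$ is simple and bipartite, and $Z_A(G')=Z_{A^4}(G)$. The matrix $A^4$ is
positive semidefinite and, by Section~\ref{sec:notation}, it is not
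block-rank-1. So it suffices to show that $\Eval_3(A)$ is hard when $A$ is also
positive semidefinite. Some component of such an $A$ has rank at least~2, or
$A$ would be block-rank-1. By Lemma~\ref{lem:pin} we may assume that $A$ is
connected and that $\dim S\geq2$.

The earlier proofs replace edges by many parallel edges, which we cannot do.
Instead we perturb the leading eigenvector $\psi$ of $T_2$ in the direction of
the second eigenspace~$E$. We shall encode a bit on two legs, according to
which of them carries a vector of~$E$ and which carries~$\psi$. (This is the
``dual-rail'' encoding of quantum optics.) The Lie algebras $\fg_k$ will let us
apply any Boolean function to these bits. The vectors in $E$ contribute an
extra factor to the value of a network, and we must arrange that this factor
is not zero.

The operator $T_2=\sum_xv_xv_x^\tp$ has the same non-zero eigenvalues as~$A$,
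with the same multiplicities. By the Perron--Frobenius theorem, the largest
eigenvalue $\lambda$ is simple, and $A$ has a positive eigenvector $\xi$
for~it. Let $\psi$ be the unit vector in the direction of $\sum_x\xi_xv_x$.
Then $T_2\psi=\lambda\psi$ and $\ip\psi{v_x}>0$ for every~$x$. Put
$N=T_2/\lambda$. Let $\theta\in(0,1)$ be the second largest eigenvalue of~$N$,
let $E$ be its eigenspace, and let $\varphi_1,\ldots,\varphi_m$ be an algebraic
orthonormal basis of~$E$. As $t\to\infty$,
\begin{equation}\label{eq:N}
N^t=\psi\otimes\psi+\theta^t\sum_i\varphi_i\otimes\varphi_i+o(\theta^t).
\end{equation}
Since $N^tT_1\to\ip\psi{T_1}\psi\neq0$, the vector $\psi$ is attainable. Define
\[
K=\sum_x\ip\psi{v_x}\,v_xv_x^\tp,\qquad
Y_y=K^{-1}\sum_x\ip y{v_x}\,v_xv_x^\tp\quad(y\in S).
\]
The operator $K$ is positive definite, and is obtained by attaching $\psi$
to~$T_3$. So $K^{-1}$ exists and is attainable. We have
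\[
Y_\psi=\Id,\qquad Y_y\psi=K^{-1}Ky=y.
\]

Say that an operator $X$ on $S$ has \emph{weight} $\rho$ if $NXN^{-1}=\rho X$.
Such an operator maps the $\mu$-eigenspace of $N$ into the
$\rho\mu$-eigenspace, so it is nilpotent if $\rho\neq1$. Weights multiply under
products, and transposition inverts them. Every operator is uniquely a sum of
components of distinct weights. Likewise an operator on $S^{\otimes k}$ splits
into components having a weight in each factor. If the operator is in $\fg_k$
then so are these components. This is because conjugations by $N$ in the $k$
factors are commuting diagonalisable maps, which preserve the subspace $\fg_k$
by Lemma~\ref{lem:lie}.

Let $a_i$ be the component of $Y_{\varphi_i}$ of weight~$\theta$. It is
algebraic and, since $Y_{\varphi_i}\psi=\varphi_i\in E$, it satisfies
$a_i\psi=\varphi_i$. For
$\tau=\sum\tau_{i_1\ldots i_k}\varphi_{i_1}\otimes\cdots\otimes\varphi_{i_k}$
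in $E^{\otimes k}$, put
\[
a(\tau)=\sum\tau_{i_1\ldots i_k}\,a_{i_1}\otimes\cdots\otimes a_{i_k},
\qquad\text{so that}\qquad a(\tau)\psi^{\otimes k}=\tau.
\]
Let $\cD_k=\{\tau\in E^{\otimes k}:a(\tau)\in\fg_k\}$. This is a vector space,
closed under permutation of the legs. It consists of the directions in which
we can perturb $\psi^{\otimes k}$, in the following sense.

\begin{lemma}\label{lem:direction}
For $\tau\in E^{\otimes k}$, the following are equivalent.
\begin{enumerate}
\item $\tau\in\cD_k$.
\item $\tau=X\psi^{\otimes k}$ for some $X\in\fg_k$.
\item There is an attainable set $\{U_1,U_2,\ldots\}$ with
$U_t=\psi^{\otimes k}+\varepsilon_t\tau+o(\varepsilon_t)$, where
$0<\varepsilon_t\to0$.
\end{enumerate}
Moreover, $\sum_ia_i\otimes a_i$ and $\sum_ia_i^\tp\otimes a_i$ are in~$\fg_2$.
\end{lemma}

\begin{proof}
For (1)$\Rightarrow$(2), take $X=a(\tau)$. For (2)$\Rightarrow$(3), take
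$U_t=e^{X/t}\psi^{\otimes k}$. Now assume~(3). Extend
$y_1\otimes\cdots\otimes y_k\mapsto Y_{y_1}\otimes\cdots\otimes Y_{y_k}$
linearly to a map $U\mapsto Y(U)$. This map is performed by a fixed network,
which attaches $T_3$ and $K^{-1}$ to each leg of~$U$. So the operators
\[
Y(U_t)=\Id+\varepsilon_tY(\tau)+o(\varepsilon_t)
\]
form an attainable set, and $Y(\tau)\in\fg_k$ by Lemma~\ref{lem:lie}(1). Its
component of weight $\theta$ in every factor is $a(\tau)$. This gives~(1).

By \eqref{eq:N}, condition (3) holds for
$\tau=\sum_i\varphi_i\otimes\varphi_i$, so $\sum_ia_i\otimes a_i\in\fg_2$.
Repeat the argument with $Y_y^\tp$ in the first factor, which only exchanges
two legs of the network. It shows that
$\sum_iY_{\varphi_i}^\tp\otimes Y_{\varphi_i}\in\fg_2$. The component of
weights $(\theta^{-1},\theta)$ is $\sum_ia_i^\tp\otimes a_i$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $\tau\in\cD_k$ and $\tau'\in\cD_{k'}$. Join $\ell\geq1$ legs of $\tau$ to
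$\ell$ legs of~$\tau'$, where $k+k'>2\ell$. The resulting tensor $\tau''$ is
in $\cD_{k+k'-2\ell}$.
\end{lemma}

\begin{proof}
Join the same legs of $e^{a(\tau)}\psi^{\otimes k}$ and
$e^{\varepsilon a(\tau')}\psi^{\otimes k'}$. As $\varepsilon$ varies, this
gives an attainable set. In the $j$th term of either exponential series, every
leg lies in the $\theta^j$-eigenspace of~$N$. These eigenspaces are orthogonal
and $\ell\geq1$, so only pairs of terms with the same $j$ contribute. The
result is
$\psi^{\otimes(k+k'-2\ell)}+\varepsilon\tau''+O(\varepsilon^2)$, and
Lemma~\ref{lem:direction} applies.
\end{proof}

So far we have exhibited a direction only for $k=2$. The next lemma provides
larger arities.

\begin{lemma}\label{lem:large}
For arbitrarily large $k$, the space $\cD_k$ contains a non-zero algebraic
tensor.
\end{lemma}

\begin{proof}
Let $\fl$ be the real Lie algebra generated by the operators $a_i$
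and~$a_i^\tp$. It is closed under transposition. We first show that
$[\fl,\fl]=\fl$. Suppose that $z\in\fl$ is orthogonal to $[\fl,\fl]$ in the
inner product $\tr(X^\tp X')$. For $X,X'\in\fl$ we have
\[
0=\tr\bigl(z^\tp[X,X']\bigr)=\tr\bigl([z^\tp,X]X'\bigr).
\]
Taking $X'=[z^\tp,X]^\tp$ shows that $z^\tp$ commutes with~$\fl$. Each
generator $b$ is nilpotent, so $z^\tp b$ is nilpotent and has trace zero. Thus
$z$ is orthogonal to the generators as well as to $[\fl,\fl]$. These together
span~$\fl$, so $z=0$.

It follows that $\fl$ equals every term of its lower central series. Hence,
for any~$k_0$, it is spanned by brackets $[b_1,[b_2,\ldots,b_k]\ldots]$ of
$k\geq k_0$ generators. Each such bracket has a weight. Express $a_1$ in this
way, and keep only the terms of weight~$\theta$. Since $a_1\psi\neq0$, some
bracket of weight~$\theta$ and length $k\geq k_0$ does not annihilate~$\psi$.
Fix one. Put $b^j_i=a_i$ for all~$i$ if its $j$th entry is one of the~$a_i$,
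and put $b^j_i=a_i^\tp$ for all~$i$ otherwise. Then every operator
\[
B_{i_1\ldots i_k}=[b^1_{i_1},[b^2_{i_2},\ldots,b^k_{i_k}]\ldots]
\]
has weight~$\theta$. So the vectors $B_{i_1\ldots i_k}\psi$ lie in~$E$, and at
least one is non-zero.

Number the factors of $S^{\otimes(k+1)}$ from $0$ to~$k$. Let $X_j$ act as
$\sum_ib^j_i\otimes a_i$ on factors $0$ and~$j$, and as the identity on the
others. By Lemmas~\ref{lem:lie} and~\ref{lem:direction}, $X_j\in\fg_{k+1}$.
Different $X_j$ overlap only in factor~$0$, so
\[
[X_1,[X_2,\ldots,X_k]\ldots]
=\sum_{i_1,\ldots,i_k}B_{i_1\ldots i_k}\otimes a_{i_1}\otimes\cdots\otimes a_{i_k}.
\]
This element of $\fg_{k+1}$ maps $\psi^{\otimes(k+1)}$ to
$\sum(B_{i_1\ldots i_k}\psi)\otimes\varphi_{i_1}\otimes\cdots\otimes\varphi_{i_k}$.
That is a non-zero algebraic tensor in $E^{\otimes(k+1)}$, and it lies in
$\cD_{k+1}$ by Lemma~\ref{lem:direction}.
\end{proof}

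A network built from arbitrary members of the spaces $\cD_k$ might have value
zero. We avoid this by using projectors. For $k>j\geq1$, regard
$\tau\in\cD_k$ as a linear map $E^{\otimes(k-j)}\to E^{\otimes j}$, whose
output is on the first $j$ legs. Let $R_j$ be the sum of the ranges of these
maps, over all $k>j$ and all algebraic $\tau\in\cD_k$. Let $\Pi_j$ be the
orthogonal projector onto~$R_j$, regarded as a tensor in $E^{\otimes2j}$.

\begin{lemma}\label{lem:projector}
Each $\Pi_j$ is algebraic and lies in $\cD_{2j}$. For $\ell\geq j$, the space
$R_\ell$ is non-zero, and its members are fixed by $\Pi_j$ acting on any $j$
of their $\ell$ legs, in any order.
\end{lemma}

\begin{proof}
Choose finitely many algebraic $\tau$ whose ranges span~$R_j$, and let $Q$ be
the sum of the operators $\tau\tau^\tp$. Then $Q$ is algebraic and positive
semidefinite, with range~$R_j$. By Lemma~\ref{lem:glue}, $Q$ and all its
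positive powers are in $\cD_{2j}$. The projector $\Pi_j$ is a polynomial
in~$Q$, with algebraic coefficients and no constant term. This proves the
first assertion.

Lemma~\ref{lem:large} gives $R_\ell\neq0$. Contracting the last $\ell-j$ legs
of a member of $R_\ell$ with any tensor gives a member of~$R_j$, directly from
the definition. Hence $R_\ell\subseteq R_j\otimes E^{\otimes(\ell-j)}$.
Finally, $R_\ell$ is closed under permutation of the legs, because each $\cD_k$
is.
\end{proof}

We now introduce the bits. Let $W_r$ be the $\theta^r$-eigenspace of
$N\otimes N$ in $S\otimes S$, for $r=0,1,\ldots$. These spaces are mutually
orthogonal, and only finitely many are non-zero. Let $\delta_0,\delta_1$ be the
standard basis of~$\R^2$. Identify $E\otimes\R^2$ isometrically with a subspace
of~$W_1$ by
\[
y\otimes\delta_0\mapsto y\otimes\psi,\qquad
y\otimes\delta_1\mapsto\psi\otimes y.
\]
For $\tau\in E^{\otimes k}$ and $h:\{0,1\}^k\to\R$, this identifies
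$\tau\otimes h$ with a tensor in $W_1^{\otimes k}$.

\begin{lemma}\label{lem:lift}
Let $\tau\in\cD_k$ be algebraic and let $h:\{0,1\}^k\to\{0,1\}$. There are
algebraic tensors $U_r\in W_r^{\otimes k}$, with $U_1=\tau\otimes h$, such that
$U(z)=\sum_{r\geq0}z^rU_r$ is attainable for every real~$z$.
\end{lemma}

\begin{proof}
Index the factors of $(S\otimes S)^{\otimes k}$ by pairs $(i,b)$, where
$1\leq i\leq k$ and $b\in\{0,1\}$. For $\mathbf b\in\{0,1\}^k$, let
$X_{\mathbf b}$ act as $a(\tau)$ on the factors $(1,b_1),\ldots,(k,b_k)$, and
as the identity on the others. By Lemma~\ref{lem:lie},
$X=\sum_{\mathbf b}h(\mathbf b)X_{\mathbf b}$ is in $\fg_{2k}$. So
$U(z)=e^{zX}\psi^{\otimes2k}$ is attainable. The operator $X$ maps
$W_r^{\otimes k}$ into $W_{r+1}^{\otimes k}$, so
$U_r=X^r\psi^{\otimes2k}/r!$ lies in $W_r^{\otimes k}$. Finally,
$X\psi^{\otimes2k}=\tau\otimes h$, because $a(\tau)\psi^{\otimes k}=\tau$.
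\end{proof}

\begin{lemma}\label{lem:final}
$\Bool\preceq\Eval_3(A)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be an instance of $\Bool$ with $\ell$ edges and value
$\operatorname{val}(\Gamma)$. Replace every edge by two parallel edges, called
its first and second copies, each carrying the space $S\otimes S$. Consider a
node of degree $j$ with label~$h$. Apply Lemma~\ref{lem:lift} with $k=2j$, to
$\tau=\Pi_j$ and the function
\[
h'(\mathbf b,\mathbf b')=
\begin{cases}h(\mathbf b)&\text{if }\mathbf b'=(0,\ldots,0),\\
0&\text{otherwise.}\end{cases}
\]
The row legs of $\Pi_j$ and the arguments $\mathbf b$ go on the first copies of
the incident edges. The column legs and the arguments $\mathbf b'$ go on the
second copies. Label one chosen node by its tensor $U(z)$, and every other node
by its tensor $U(1)$.

The value of this network is a polynomial in~$z$. Its degree is at most
$r_0=\max\{r:W_r\neq0\}$, which depends only on~$A$. So we can recover its
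coefficients from the values at $z=0,\ldots,r_0$. Only $\Pi_1,\Pi_2,\Pi_3$ are
used, and all labels come from a fixed finite set of attainable algebraic
tensors. Lemma~\ref{lem:interpolate} therefore reduces these evaluations to
$\Eval_3(A)$.

The spaces $W_r$ are orthogonal and $\Gamma$ is connected. So the coefficient
of $z$ is the value obtained by giving \emph{every} node its tensor
$U_1=\Pi_j\otimes h'$. This is the product of a network over $E$ and a network
over~$\R^2$, and it equals
\begin{equation}\label{eq:factor}
\tr(\Pi'\Pi'')\cdot\operatorname{val}(\Gamma).
\end{equation}
Here $\Pi'$ and $\Pi''$ act on $E^{\otimes\ell}$, with one factor for each edge
of~$\Gamma$. They are the tensor products of the projectors $\Pi_j$ at the
nodes on the two sides of the bipartition. By Lemma~\ref{lem:projector}, both
fix the non-zero space~$R_\ell$, so $\Pi'\Pi''\neq0$. They are orthogonal
projectors, so
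\[
\tr(\Pi'\Pi'')=\tr\bigl((\Pi'\Pi'')(\Pi'\Pi'')^\tp\bigr)>0.
\]
To compute this trace, repeat the reduction with each label of $\Gamma$
replaced by the indicator of the all-zero tuple. That Boolean network has
value~1. Dividing \eqref{eq:factor} by the trace gives
$\operatorname{val}(\Gamma)$.
\end{proof}

Theorem~\ref{thm:three} follows from Lemmas~\ref{lem:bool}
and~\ref{lem:final}.

\section{The proof of Lemma~\ref{lem:quotient}}\label{sec:quotient}

We separate the information that a constraint can read from a variable from
the weight that it gives to that variable. The decomposition is related to the
vector representations of~\cite{CCL}, and to the use of block-rank-1 matrices
for Holant problems by Lin and Wang~\cite{LW}. We may discard identically zero
functions and assume that $\cF$ is non-empty.

A \emph{position} is a pair $p=(f,i)$, where $f\in\cF$ and $i$ indexes an
argument of~$f$. Let $M_p$ be the matrix of $f$ whose rows are indexed by the
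$i$th argument. It has a single column if $f$ is unary. If some $M_p$ is not
block-rank-1, then an instance with one constraint shows that $\cF$ is not
$\Delta$-balanced, and the algorithm stops.

Otherwise, group the indices of the non-zero rows of $M_p$ into \emph{blocks}
of proportional rows, and let $\Omega_p$ be the set of blocks. For
$B\in\Omega_p$ there is a non-negative unit vector $u_B\in\R^{[q]}$, with
support~$B$, such that every column of $M_p$ is a multiple of one of these
vectors. We regard blocks belonging to different positions as distinct. For
each~$p$, the vectors $u_B$ with $B\in\Omega_p$ have disjoint supports. Hence
there is a non-negative function $\hat f$ with
\[
f(x_1,\ldots,x_k)=\sum_{B_1,\ldots,B_k}\hat f(B_1,\ldots,B_k)
\prod_{i=1}^ku_{B_i}(x_i),
\]
where $B_i$ ranges over $\Omega_{(f,i)}$. For a non-empty tuple
$P=(p_1,\ldots,p_d)$ of positions, possibly with repeats, define
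\[
e_P(B_1,\ldots,B_d)=\sum_{x\in[q]}\prod_{j=1}^du_{B_j}(x)
\qquad(B_j\in\Omega_{p_j}).
\]
Let $\cF_\Delta$ consist of all the $\hat f$ and all the $e_P$ with
$|P|\leq\Delta$. Its domain is the disjoint union of the sets~$\Omega_p$, and
the functions are extended by zero. It can be computed from $\cF$
and~$\Delta$.

Let $I$ be an instance over $\cF$ in which each terminal occurs once. Discard
unused variables, which contribute only a power of~$q$. Form an instance
$\hat I$ with one variable for each \emph{occurrence} in~$I$. Replace each
constraint $f$ by~$\hat f$. For each non-terminal variable of~$I$, apply $e_P$
to its occurrences, where $P$ lists their positions. If $I$ generates $g$ and
$\hat I$ generates~$\hat g$, then
\begin{equation}\label{eq:hat}
g(x_1,\ldots,x_t)=\sum_{B_1,\ldots,B_t}\hat g(B_1,\ldots,B_t)
\prod_{j=1}^tu_{B_j}(x_j).
\end{equation}
At most one term of this sum is non-zero. So corresponding flattenings of $g$
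and $\hat g$ differ only by duplicated, positively scaled, or zero rows and
columns. One is block-rank-1 exactly when the other is. If $I$ has degree at
most~$\Delta$, then $\hat I$ is an instance over $\cF_\Delta$. This proves
part~(1) of the lemma, by taking $t=0$, and the ``if'' direction of part~(2).

For the converse we must copy variables over $\Omega_p$ arbitrarily often.
Consider non-negative functions in which each argument ranges over one
set~$\Omega_p$, called its \emph{sort}. We form networks of these as before,
joining only legs of the same sort. Call a set $\cH$ of such functions
\emph{good} if every flattening of every network over $\cH$ is block-rank-1.
Adding networks over $\cH$ to a good set $\cH$ keeps it good. Write $g^s$ for
the entrywise power of~$g$, with $0^s=0$ for all real~$s$.

\begin{lemma}\label{lem:power}
Suppose that $\cH$ is good, and that $g^s$ is a network over $\cH$ for every
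positive integer~$s$. Then $\cH\cup\{g^s\}$ is good for every real~$s$.
\end{lemma}

\begin{proof}
Fix a network using $g^s$, and a flattening of it. By non-negativity, the
support of this matrix does not depend on~$s$. Taking $s=1$ shows that it is a
union of rectangles with no common rows or columns. A $2\times2$ minor inside a
rectangle has the form $\sum_ic_i\lambda_i^s$, with distinct positive
$\lambda_i$. It vanishes for all positive integers~$s$, so every $c_i$ is zero
by the Vandermonde determinant.
\end{proof}

\begin{lemma}\label{lem:good}
If $\cF$ is $\Delta$-balanced and $\Delta\geq3$, then there is a good set that
contains $\cF_\Delta$ and the equality functions of all positive arities on
each~$\Omega_p$.
\end{lemma}

\begin{proof}
Let $\cH$ consist of all the functions $\hat g$ in~\eqref{eq:hat} that arise
from instances of degree at most~$\Delta$. Their flattenings are block-rank-1.
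The vectors $u_B$ of one position are orthonormal, so $e_{(p,p)}$ is the
identity matrix. Thus joining two legs of sort $p$ corresponds to identifying
two terminals and summing over the resulting variable, which has two
occurrences. So $\cH$ is closed under forming networks, and is good. It
contains each~$\hat f$.

For $p=(f,i)$, take two copies of $f$ that share all variables except the
$i$th. They generate
\[
M_pM_p^\tp=\sum_{B\in\Omega_p}r_p(B)\,u_Bu_B^\tp,
\qquad\text{where }r_p(B)>0.
\]
So the diagonal matrix with entries $r_p(B)$ is in~$\cH$. Given $P$ with
$|P|\leq\Delta$, take one such instance for each~$p_j$, and merge one terminal
from each into a single summed variable. This shows that
$e_P(B_1,\ldots,B_d)\prod_jr_{p_j}(B_j)$ is in~$\cH$. Entrywise powers of a
diagonal matrix are matrix powers. So Lemma~\ref{lem:power} lets us add the
inverses of the diagonal matrices~$r_p$, one at a time, and then all $e_P$ with
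$|P|\leq\Delta$.

The function $e_{(p,p,p)}$ is zero unless its three arguments are equal, and it
takes the value $m(B)=\sum_xu_B(x)^3>0$ at $(B,B,B)$. Two copies, joined along
two legs, give the diagonal matrix with entries $m(B)^2$. By
Lemma~\ref{lem:power} with $s=-1/2$, we may add the diagonal matrix with
entries $1/m(B)$. Attaching it to $e_{(p,p,p)}$ gives ternary equality
on~$\Omega_p$. Networks of ternary equalities give equalities of every positive
arity.
\end{proof}

Now consider any instance over $\cF_\Delta$. If some variable occurs with two
different sorts, the generated function is zero. Unused variables only scale a
flattening or duplicate its rows or columns. Replace every other variable by an
equality of its sort, with an extra free leg if it is a terminal. Apart from
zero rows and columns, we obtain a network over the good set of
Lemma~\ref{lem:good}. Hence $\cF_\Delta$ is balanced, and
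Lemma~\ref{lem:quotient} is proved.

\section{The proof of Theorem~\ref{thm:threshold}}\label{sec:threshold}

\begin{proof}[Proof of part (1)]
Put $D=q(q+1)/2$. The hypothesis says that $\Delta\geq(q-1)+(D-1)$, and it
implies $\Delta\geq\max\{3,q\}$. Let $\cF$ be $\Delta$-balanced, and let $\cH$
be the good set of Lemma~\ref{lem:good}. Since $\cH$ contains equalities, the
entrywise positive integer powers of its members are networks over it. By
Lemma~\ref{lem:power}, we may assume that $\cH$ contains the support indicator
$e_P^0$ whenever $|P|\leq\Delta$. By~\eqref{eq:hat}, it suffices to show that
$\cH$ stays good when we add $e_P$ for tuples $P$ of all lengths.

Let $w_p=\sum_{B\in\Omega_p}u_B$. For a tuple~$P$, let $X_P\subseteq[q]$ be
the set on which all its functions $w_{p_j}$ are positive. If $X_P$ is empty
then $e_P=0$, so suppose that it is not. The blocks of the positions in $P$
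induce a common refinement, which is a partition of~$X_P$. We can choose at
most $q-|X_P|$ entries of $P$ that suffice to cut $[q]$ down to~$X_P$, and at
most $|X_P|-1$ more that suffice to induce this partition. So there is a
non-empty subtuple~$Q$, with $|Q|\leq q-1$, such that $X_Q=X_P$ and $Q$ induces
the same partition. Reorder $P$ so that $Q=(p_1,\ldots,p_c)$, and write
$\mathbf B=(B_1,\ldots,B_c)$. If $B_1\cap\cdots\cap B_c$ is non-empty, it lies
inside a single block of each remaining position. Therefore
\begin{equation}\label{eq:split}
e_P(B_1,\ldots,B_d)=h_{Q,\omega}(\mathbf B)\prod_{j>c}e^0_{(Q,p_j)}(\mathbf B,B_j),
\end{equation}
where
\[
\omega=\prod_{j>c}w_{p_j},\qquad
h_{Q,\omega}(\mathbf B)=\sum_{x\in X_Q}\omega(x)\prod_{j\leq c}u_{B_j}(x).
\]

Call a function $\omega$ on $X_Q$ \emph{admissible} if it is a product,
possibly empty, of functions $w_p$ that are positive on~$X_Q$.
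By~\eqref{eq:split}, it is enough to add all $h_{Q,\omega}$ with $|Q|\leq q-1$
and $\omega$ admissible. The support of $h_{Q,\omega}$ does not depend
on~$\omega$. If $\omega$ has at most $D-1$ factors, then $h_{Q,\omega}$ is
obtained by summing out arguments of some $e_{P'}$ with $|P'|\leq\Delta$. In
that case it is already a network over~$\cH$.

Let $V_t$ be the span of the tensors $\omega\otimes\omega$, for admissible
$\omega$ with at most $t$ factors. These are symmetric tensors, so
$\dim V_t\leq D$, and $\dim V_0=1$. The space $V_{t+1}$ is spanned by $V_t$ and
its entrywise products with the relevant $w_p\otimes w_p$. So the sequence is
constant as soon as two successive terms agree. Hence $V_{D-1}$ contains
$\omega\otimes\omega$ for every admissible~$\omega$.

Take a flattening of a network over $\cH$ with additional nodes
$h_{Q_i,\omega_i}$. Its support is independent of the~$\omega_i$. Each entry is
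linear in each~$\omega_i$, so each $2\times2$ minor is a multilinear function
of the tensors $\omega_i\otimes\omega_i$. When all $\omega_i$ have at most
$D-1$ factors, the matrix is block-rank-1, and the minors inside its rectangles
vanish. By multilinearity they vanish for all admissible~$\omega_i$.
\end{proof}

\begin{proof}[Proof of part (2)]
We use two sets with equal power sums, as in the Prouhet--Tarry--Escott
problem. Let $s=\Delta+1$. For a small rational $\eta>0$, the polynomial
$\prod_{i=1}^s(t-i)+\eta$ has $s$ distinct positive roots
$\rho_1,\ldots,\rho_s$. On the domain $\{0,1\}\times\{1,\ldots,s\}$, put
$u(0,i)=i$ and $u(1,i)=\rho_i$. Let $m_k(\alpha)=\sum_iu(\alpha,i)^k$. By
Newton's identities, $m_k(0)=m_k(1)$ for $k\leq\Delta$, and
$m_s(0)\neq m_s(1)$. Call the first coordinate of a domain element its bit.
Let $f(x,y,z)=u(x)u(y)u(z)$ if the bits of $x,y,z$ have even sum, and let
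$f(x,y,z)=0$ otherwise.

Consider an instance of degree at most~$\Delta$ whose terminals
$x_1,\ldots,x_t$ occur once each. Summing over the second coordinate of any
other variable gives a factor independent of its bit. The bits satisfy a
homogeneous linear system over $\mathrm{GF}(2)$. So the generated function is a
constant multiple of $\prod_ju(x_j)$ times the indicator of a linear subspace.
Its flattenings are block-rank-1, and $\{f\}$ is $\Delta$-balanced.

Now take the constraints $f(x,y,z)$ and $f(z,y_i,z_i)$ for $1\leq i\leq\Delta$,
with terminals $x$ and~$y$. This instance has degree $\Delta+1$. It generates a
positive multiple of $u(x)u(y)\,m_s(\alpha\oplus\beta)$, where $\alpha$ and
$\beta$ are the bits of $x$ and~$y$. This matrix is positive and has rank~2, so
it is not block-rank-1.
\end{proof}

\section{Appendix: complex weights}

Here we prove Theorem~\ref{thm:complex}. Generated functions and flattenings
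are defined as before. Their values lie in a number field~$\mathbb K$. Let $L$
be the number of roots of unity in~$\mathbb K$.

We recall the \emph{purification} of~\cite{CC}. Given finitely many non-zero
algebraic numbers, choose multiplicatively independent $\gamma_1,\ldots,\gamma_s$
such that each number is a root of unity times a product of integer powers of
the~$\gamma_i$. The purification $\pi$ is the multiplicative map that sends
$\gamma_i$ to the $i$th prime and fixes $0$ and all roots of unity. Thus
$|\pi(b)|=1$ if and only if $b$ is a root of unity. We apply $\pi$ and
$|\cdot|$ to matrices entrywise. We use two known results. The first combines
the algorithm of~\cite{CC} with the theorem of~\cite{LM} that the Block
Orthogonality condition implies the other two conditions of~\cite{CC}.

\begin{theorem}[Cai and Chen~\cite{CC}; Liu and Meng~\cite{LM}]\label{thm:BO}
Regard each generated function $F$ of arity at least two as a matrix whose
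columns are indexed by its last argument. Suppose that, for every such $F$ and
every purification $\pi$ defined on its values, $|\pi F|$ is block-rank-1, and
any two rows of $\pi F$ with the same non-empty support are either proportional
or orthogonal (in the Hermitian sense) on each level set of their moduli. Then
$\nCSP(\cF)$ is in \FP.
\end{theorem}

\begin{theorem}[Cai and Govorov~\cite{CG}]\label{thm:CG}
For a complex symmetric matrix~$B$, either $Z_B$ is computable in polynomial
time on all loopless multigraphs, or it is \nP-hard on those of maximum degree
at most~$\Delta$, for some~$\Delta$.
\end{theorem}

Following~\cite{CG}, call a matrix $M$ \emph{multiplicatively block-rank-1} if,
for any two rows with intersecting supports, the supports are equal and the
ratios of corresponding non-zero entries agree up to roots of unity. This says
that $|\pi M|$ is block-rank-1, whichever $\pi$ is chosen.
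Theorem~\ref{thm:complex} follows from Lemmas~\ref{lem:ceasy}
and~\ref{lem:chard} below.

\begin{lemma}\label{lem:ceasy}
If all flattenings of all generated functions are multiplicatively
block-rank-1, then $\nCSP(\cF)$ is in \FP.
\end{lemma}

\begin{proof}
We check the hypothesis of Theorem~\ref{thm:BO}, using functions $A_r$ of the
kind employed in~\cite{CC}. We know that $|\pi F|$ is block-rank-1. Let $x$ and
$y$ index rows with the same non-empty support~$J$. For $z\in J$ we can write
$F(y,z)=c\,\zeta_zF(x,z)$, where $c$ is the ratio at one chosen column and
$\zeta_z^L=1$. Put $\nu_z=F(x,z)^L$. The level sets of $\nu_z$ are exactly
those of $|\pi F(x,z)|$. We must show that the $\zeta_z$ are all equal, or that
they sum to zero on every level set.

For $r\geq1$, the function $A_r(x',y')=\sum_zF(x',z)F(y',z)^{rL-1}$ is
generated. Put $s_j(r)=\sum_{z\in J}\zeta_z^j\nu_z^r$ for $j\in\{-1,0,1\}$.
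Then
\[
A_r(x,x)=s_0(r),\quad A_r(y,y)=c^{rL}s_0(r),\quad
A_r(y,x)=c\,s_1(r),\quad A_r(x,y)=c^{rL-1}s_{-1}(r).
\]
If these are all non-zero, then $s_1s_{-1}/s_0^2$ is a root of unity
in~$\mathbb K$, by hypothesis. So, for all $r\geq1$,
\begin{equation}\label{eq:ring}
s_0\,s_1\,s_{-1}\bigl((s_1s_{-1})^L-s_0^{2L}\bigr)=0.
\end{equation}
The multiplicative group $\Lambda$ generated by the $\nu_z$ consists of $L$th
powers in~$\mathbb K$, so it is torsion-free. Its complex group ring is
therefore a ring of Laurent polynomials, and has no zero divisors. The
sequences $(\nu^r)_{r\geq1}$, for $\nu\in\Lambda$, are linearly independent.
Hence \eqref{eq:ring} holds in the group ring, with
$s_j=\sum_z\zeta_z^j[\nu_z]$. Clearly $s_0\neq0$. If the $\zeta_z$ have
non-zero sum on some level set, then $s_1$ and $s_{-1}$ are non-zero too, so
$(s_1s_{-1})^L=s_0^{2L}$. Sending every $[\nu]$ to~$1$ gives
$|\sum_z\zeta_z|=|J|$. Thus all the $\zeta_z$ are equal.
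\end{proof}

\begin{lemma}\label{lem:chard}
If a flattening $M$ of a generated function is not multiplicatively
block-rank-1, then $\nCSP_\Delta(\cF)$ is hard for some~$\Delta$.
\end{lemma}

\begin{proof}
Let $B=\left(\begin{smallmatrix}0&M\\M^\tp&0\end{smallmatrix}\right)$ and
$A=|\pi B|$. By Theorem~\ref{thm:three}, $Z_A$ is hard on simple graphs of
maximum degree~3. A product $b$ of at most $d$ entries of $B$ takes only $p(d)$
values, for some polynomial bound~$p$. The corresponding product of entries of
$A$ is $|\pi(b)|$. By Lagrange interpolation, it equals
$\sum_{i=1}^{p(d)}c_ib^i$, with coefficients independent of~$b$ and computable
in time polynomial in~$d$.

Divide the edges of the input $G$ into groups of size at most~$d$. In each
group choose an $i\leq p(d)$, and replace every edge of the group by $i$
parallel edges. This expresses $Z_A(G)$ as a linear combination of at most
$p(d)^{|E(G)|/d+1}$ values of~$Z_B$, on multigraphs with the same vertices and
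maximum degree at most $3p(d)$.

Taking $d=|E(G)|$ shows that $Z_B$ is \nP-hard. By Theorem~\ref{thm:CG}, it is
\nP-hard at some bounded degree. (If the first alternative of that theorem
holds, then $\nP\subseteq\FP$ and this is trivial.) Next assume \nETH, so that
$Z_A$ has no $O(2^{cn})$-time algorithm at degree~3, for some $c>0$. Choose a
constant $d$ for which the number of queries is $O(2^{cn/3})$. Then $Z_B$ has
no $O(2^{cn/3})$-time algorithm at degree $3p(d)$. Hence $Z_B$ is hard at some
bounded degree~$\Delta'$.

Finally, let $G$ be a connected loopless multigraph with an edge, of degree at
most~$\Delta'$. If $G$ is not bipartite then $Z_B(G)=0$. Otherwise $Z_B(G)$ is
a sum of two terms, according to which side receives the row indices of~$M$.
Each term is the partition function of an instance over~$\cF$, obtained by
replacing every edge with a copy of a fixed instance that generates~$M$. These
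instances have linear size and bounded degree.
\end{proof}

\end{document}
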